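\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cnv}[thm]{Convention}
\newtheorem{exa}[thm]{Example}
\newtheorem{qst}[thm]{Question}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Gm}{\Gamma}
\newcommand{\gm}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\sm}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}

\title[Cantor crossed products by amenable groups]{The C*-algebras of free minimal actions of amenable groups on the Cantor set}
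\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the crossed products by free minimal actions of amenable groups on the Cantor set are exactly the stably finite unital classifiable C*-algebras with real rank zero. One group realizes all of them. More generally, for every torsion free amenable group $\Gm$ containing $\Z^4$, we realize every Elliott invariant of this kind, with the reduced K-theory of $C^*(\Gm)$ added as a direct summand.
\end{abstract}

\maketitle

In~\cite{Ph}, Phillips showed that the crossed product of the Cantor set by a free minimal action of $\Z^d$ has real rank zero and stable rank one, and that traces determine the order on its $K_0$-group. He asked what happens for other amenable groups, and which C*-algebras these crossed products are. The regularity part of the problem is now settled. Call a C*-algebra \emph{classifiable} if it is unital, simple, separable, nuclear, and $\mathcal{Z}$-stable, and satisfies the Universal Coefficient Theorem. Following Kerr~\cite{Ke} and Kerr and Naryshkin~\cite{KN}, Glasner and Liu~\cite{GL} proved that every free minimal action of a countable amenable group on the Cantor set has a classifiable crossed product. This algebra is stably finite and has real rank zero.

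We prove the converse (Theorem~\ref{Main}). Every stably finite classifiable C*-algebra with real rank zero is such a crossed product. The group can be chosen in advance: any torsion free acyclic amenable group containing $\Z^4$ will do.

This follows from a theorem which does not require acyclicity (Theorem~\ref{Realize}). For a torsion free amenable group containing $\Z^4$, we prescribe the coinvariants, the invariant measures, and an arbitrary summand of the first homology of a free minimal Cantor action. There is no further homology except that of the group. If no summand is to be added to the first homology, the group need only be torsion free, amenable, and not locally cyclic. In particular, for $d \geq 4$, every pair of countable abelian groups allowed by real rank zero occurs as the K-theory of some $C^*(\Z^d, X)$, up to finitely generated free summands depending only on~$d$.

The question of which classifiable C*-algebras are transformation group C*-algebras is Problem~XLV of~\cite{STW}. Herman, Putnam, and Skau~\cite{HPS} found the range of the invariant for actions of $\Z$ on the Cantor set, and Deeley, Putnam, and Strung~\cite{DPS} studied actions of $\Z$ on other spaces. For $\Z^2$, there are examples with torsion in the coinvariants~\cite{Ma} and examples with no first cohomology beyond that of the group~\cite{CS}. Groupoid models for stably finite classifiable algebras are given in~\cite{Li} and~\cite{IR}, but they are not required to come from group actions. Ma and Wu~\cite{MW} showed that a group realizing the Jiang-Su algebra must be rationally acyclic. The closest earlier work is that of Curda, Hua, and Slutsky~\cite{CHS}, who realized that algebra using an acyclic group acting on a connected space with the cohomology of a point. We take the use of acyclic groups from these two papers.

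No Cantor system can play the role of a point, because every compact open set contributes to K-theory. We therefore build one large, nonminimal, zero dimensional system $\Om$ with the correct higher homology, and take an inverse limit of copies of~$\Om$. The connecting maps rewrite configurations inside F{\o}lner tiles, as in proofs of the Jewett-Krieger theorem, and the coinvariants are identified by an intertwining argument in the manner of Elliott. For this, the sums of finitely many integer valued functions over each tile must be prescribed exactly. The obstacle is that local changes may leave such a sum fixed modulo a prime~$p$. We remove it by an extension which makes the function divisible by $p$ in the coinvariants and leaves the higher homology alone (Lemma~\ref{Root}). The same extension supplies the torsion in $K_0$ and the divisibility of the class of the identity.

Section~\ref{Sec:Prelim} contains preliminaries and constructs a compact group which carries the first homology. Section~\ref{Sec:Layers} describes the extensions from which $\Om$ is made, and Section~\ref{Sec:Hom} computes their homology. The connecting maps are constructed in Section~\ref{Sec:Rewrite}, and the inverse limit in Section~\ref{Sec:Realize}. We pass to C*-algebras in Section~\ref{Sec:CP}, and end with examples and questions.

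\section{Homology and castles}\label{Sec:Prelim}

We begin with notation and two standard tools.

\begin{cnv}
Through Section~\ref{Sec:Realize}, $\Gm$ is a countable torsion free amenable group which is not locally cyclic. Spaces are nonempty, compact, and metrizable, and maps are continuous. A \emph{prime field} is $\Q$ or some~$\F_p$.
\end{cnv}

A $\Gm$-module is \emph{induced} if it is a direct sum of subgroups which $\Gm$ permutes freely. Its tensor product with any module is induced, and has no homology in positive degrees. A module $N$ over a field is \emph{flat} if $H_i(\Gm; N \otimes V) = 0$ for all $i \geq 1$ and all modules $V$ over that field. Since $\Gm$ is torsion free, it acts freely on the nonempty finite subsets of any free $\Gm$-set.

Let $X$ be a $\Gm$-space and let $\cV$ be a $\Gm$-sheaf on~$X$. Regard the cochains of $X$ with coefficients in $\cV$ as a chain complex of $\Gm$-modules in nonpositive degrees. We write $h_n(X; \cV)$ for the hyperhomology of $\Gm$ with coefficients in this complex, and $h_n(X) = h_n(X; \Z)$. There is a convergent spectral sequence
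\begin{equation}\label{SS}
H_i(\Gm; H^q(X; \cV)) \Longrightarrow h_{i - q}(X; \cV).
\end{equation}
For an equivariant map $X' \to X$, the mapping cone gives relative groups, with a similar spectral sequence and an exact sequence
\[
\cdots \to h_{n + 1}(X', X) \to h_n(X) \to h_n(X') \to h_n(X', X) \to \cdots.
\]
These groups are invariant under equivariant homotopy, take inverse limits to direct limits, and satisfy the universal coefficient theorem. In particular, $h_n$ is torsion free if $h_{n + 1}$ vanishes with coefficients in every~$\F_p$. A locally constant function $f \colon X \to \Z$ has a class $[f] \in h_0(X)$. If $X$ is zero dimensional, then $h_n(X) = H_n(\Gm; C(X, \Z))$.

A \emph{castle} in a zero dimensional $\Gm$-space $Y$ is a finite family of pairs $(B, F)$, with $B \subset Y$ compact open and $F \subset \Gm$ finite, such that the sets $\gm B$, for $\gm \in F$, together partition~$Y$. We call $B$ a \emph{base}, $F$ a \emph{shape}, and $F y$, for $y \in B$, a \emph{tile}.

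\begin{thm}
(\cite{GL}, with Theorem~10.2 of~\cite{Ke}; see~\cite{KN} for elementary amenable groups.)
Every free action of a countably infinite amenable group on a zero dimensional space has castles whose shapes are arbitrarily left invariant.
\end{thm}

For $g \in C(Y, \R^r)$, let $\Av(g)$ be the compact convex set of integrals $\mu(g)$, as $\mu$ runs through the invariant probability measures. Set $\| g \|_* = \sup_{\mu} | \mu(g) |$. The averages of $g$ over sufficiently invariant tiles are uniformly close to $\Av(g)$. An integer valued function with sum zero on every tile of a castle has class zero.

\begin{lem}\label{Torus}
Let $K$ be a countable abelian group. Assume one of the following:
\begin{itemize}
\item[(1)] $K = 0$.
\item[(2)] $K$ is torsion free and $\Gm$ contains $\Z^3$.
\item[(3)] $\Gm$ contains $\Z^4$.
\end{itemize}
Then there is a submodule $P$ of a countable free $\Z \Gm$-module whose Pontryagin dual $W$ satisfies
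\[
h_0(W) = \Z [1], \qquad h_1(W) = H_1(\Gm) \oplus K, \qquad h_n(W) = H_n(\Gm) \mbox{ for $n \geq 2$}.
\]
\end{lem}

\begin{proof}
In case~(1), take $P = 0$. Otherwise, let $U = \Z[t^{\pm 1}, (1 - t)^{-1}] / \Z[t^{\pm 1}]$. This is a free abelian group with an action of $\Z$ whose invariants are $\Z$ and whose coinvariants are zero. In case~(2), let $d = 3$ and $Q_0 = K \otimes U^{\otimes 3}$. In case~(3), let $d = 4$, write $K = A / A'$ with $A$ free abelian and countable, and set
\[
R = A[s^{\pm 1}] + A'[s^{\pm 1}, (1 - s)^{-1}] \subset A[s^{\pm 1}, (1 - s)^{-1}],
\qquad Q_0 = R \otimes U^{\otimes 3}.
\]
The second summand of $R$ has no homology, and the quotient by it is $K[s^{\pm 1}]$. So in both cases $Q_0$ is a $\Z^d$-module, torsion free over $\Z$, whose homology is $K$ in degree $3$ and zero otherwise. Let $Q = \Z \Gm \otimes_{\Z[\Z^d]} Q_0$, and choose an exact sequence $0 \to P \to E \to Q \to 0$ with $E$ countable and free.

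For $q \geq 1$ there is an exact Koszul complex
\[
0 \to \Lambda^q P \to \Lambda^q E \to \Lambda^{q - 1} E \otimes Q \to \cdots \to E \otimes S^{q - 1} Q \to S^q Q \to 0.
\]
Its $q$ middle terms are induced. Thus $H_i(\Gm; \Lambda^q P) = H_{i + q}(\Gm; S^q Q)$ for $i \geq 1$. For $q = 1$, this is $K$ when $i = 2$ and zero otherwise.

We claim that it is zero when $i \geq q \geq 2$. The module $S^q Q$ is a direct sum indexed by multisets of $q$ cosets of~$\Z^d$. Their stabilizers are torsion free and virtually abelian of rank at most $d$, so have cohomological dimension at most~$d$. Hence $H_n(\Gm; S^q Q)$ is zero for $n > d$ and torsion free for $n = d$. Only $H_4(\Gm; S^2 Q)$ in case~(3) remains. Rationally it is a summand of $H_4(\Gm; Q \otimes Q) = (Q_0 \otimes Q)^{\Z^4}$. This is zero because $Q_0 \otimes \Q$ is torsion free, hence flat, over $\Q[s^{\pm 1}]$. The claim follows.

Since $H^q(W) = \Lambda^q P$ and $W$ has a fixed point, (\ref{SS}) gives the result.
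\end{proof}

We fix $K$, $P$, and $W$ from now on. The group $W$ is connected, and is an equivariant quotient of $((\R / \Z)^{\N})^{\Gm}$.

\section{Layers and moves}\label{Sec:Layers}

This section describes towers of extensions $W = \Om_0 \leftarrow \Om_1 \leftarrow \cdots$. Each $\Om_j$ will be a closed invariant subset of $\Om_{j - 1} \times A^{\Gm}$ for a finite set $A$, with the action $(\delta a)_{\gm} = a_{\gm \delta}$ on the second factor. We call $a$ the $j$th \emph{layer}, and $a_{\gm}$ its \emph{coordinate} at the \emph{site}~$\gm$.

\begin{dfn}
A \emph{layer function} is a function of finitely many coordinates of the layers. A \emph{move} is a pair $(\om, \om')$ of points of $\Om_j$ which have the same image in $W$ and differ in finitely many coordinates. For a layer function $f$, set
\[
\Delta f(\om, \om') = \sum_{\gm \in \Gm} \big( f(\gm \om') - f(\gm \om) \big).
\]
This is a finite sum. We call $f$ \emph{null} if $\Delta f = 0$ for all moves, and \emph{$p$-null} if $\Delta f \in p \Z$ for all moves.
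\end{dfn}

An \emph{arc condition} on $z \in W$ is an inequality $\mathrm{dist}(\chi(z), \, a / m) \leq \lambda / m$, with $\chi \in P$, $m \geq 1$, and $a \in \Z / m \Z$. For each finite family of triples $(\chi, m, a)$ there is a least $\lambda$ for which the conditions have a common solution. We fix $\lambda \in (1, 2)$ different from these countably many numbers. Then any finite family of arc conditions which has a solution also has a solution with strict inequalities.

\begin{dfn}\label{Layers}
We allow four kinds of layers. Here $\om \in \Om_{j - 1}$ has image $z \in W$.
\begin{itemize}
\item[(1)] A \emph{free layer} is subject to no condition.
\item[(2)] An \emph{arc layer}, for given $\chi$ and $m$, has $A = \Z / m \Z$ and the conditions $\mathrm{dist}(\chi(\gm z), \, a_{\gm} / m) \leq \lambda / m$.
\item[(3)] A \emph{color layer}, for given $s \in \Gm \setminus \{ 1 \}$, has $A = \{ 1, \dots, 7 \}$ and the conditions $a_{s \gm} \neq a_{\gm}$.
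\item[(4)] A \emph{root layer} is specified by a prime $p$, a $p$-null layer function $f \colon \Om_{j - 1} \to \Z$, and a finite set $\Sigma \subset \Gm \setminus \{ 1 \}$ generating a noncyclic group~$S$. We require that $S$ contain the sites on which $f$ depends, the elements $s$ of all earlier color layers, and the groups of all earlier root layers. The layer is an $\F_p$-valued flow $\psi$ on the graph with edges $\gm \to s \gm$, for $s \in \Sigma$. The conditions are
\[
(\dv \psi)(\gm) = \sum_{s \in \Sigma} \big( \psi_s(\gm) - \psi_s(s^{-1} \gm) \big) = f(\gm \om) \pmod{p}.
\]
\end{itemize}
\end{dfn}

For a root layer, the flows with divergence zero, or \emph{cycles}, form a compact group~$\widehat{M}$. Its dual $M$ has a resolution $0 \to \F_p \Gm \to (\F_p \Gm)^{\Sigma} \to M \to 0$, in which the first map is dual to the divergence. So for every $\F_p \Gm$-module $V$,
\begin{equation}\label{TorM}
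H_1(\Gm; M \otimes V) = V^S \qquad \mbox{and} \qquad H_i(\Gm; M \otimes V) = 0 \mbox{ for $i \geq 2$}.
\end{equation}
The resolution splits as a sequence of vector spaces. So the divergence has a continuous linear right inverse, and $\Om_j$ is homeomorphic to $\Om_{j - 1} \times \widehat{M}$.

\begin{lem}\label{Basic}
In any tower of layers:
\begin{itemize}
\item[(1)] The finitely supported cycles are dense in~$\widehat{M}$. The group $\Gm$ acts freely on $M \setminus \{ 0 \}$, and $M^{\otimes n}$ is flat for $n \geq 2$.
\item[(2)] Every move in $\Om_{j - 1}$ lifts to a move in $\Om_j$, starting at any given lift.
\item[(3)] A locally constant function on $\Om_j$ which is invariant under an infinite subgroup is constant.
\end{itemize}
\end{lem}

\begin{proof}
(1) The group $S$ is finitely generated, torsion free, amenable, and not cyclic, so it has one end. A finitely supported cochain which vanishes on the finitely supported cycles is the coboundary of a function. On each coset $S \gm$ this function is constant off a finite set, so it can be taken to have finite support. The cochain is then zero in~$M$. This proves density.

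Pairing with the translates of a finitely supported cycle is a module map $M \to \F_p \Gm$, and these maps separate points. Since $\F_p \Gm \otimes V$ has no nonzero element with infinite stabilizer, neither does $M \otimes V$. This gives freeness, and flatness follows from~(\ref{TorM}).

(2) Only a root layer needs to be changed. By the choice of $S$, the part of a move which lies in one coset $S \gm$ is again a move. Since $f$ is $p$-null, the change in the required divergence has sum zero on each coset. It is therefore the divergence of a finitely supported flow.

(3) Suppose that $\om$ and $\om'$ differ only in finitely many coordinates of the last layer. Then the distance from $\gm \om$ to $\gm \om'$ tends to zero as $\gm \to \infty$, so the function agrees at $\om$ and~$\om'$. For each kind of layer, such points $\om'$ are dense in the fiber containing~$\om$. So the function descends to $\Om_{j - 1}$, and by induction to the connected space~$W$.
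\end{proof}

\begin{dfn}
Let $Y$ be a free zero dimensional $\Gm$-space, and let $\sm \colon Y \to \Om_j$ be equivariant. Let $B \subset Y$ be compact open. Suppose that for $y \in B$ we assign, in a locally constant way, new values to finitely many coordinates of $\sm(y)$, giving a move. For arbitrary $y$, each $\gm$ with $\gm y \in B$ then prescribes a change of $\sm(y)$ near the site~$\gm$. If no coordinate and no condition of Definition~\ref{Layers} is affected by two of these changes, making all of them gives an equivariant map $\sm' \colon Y \to \Om_j$. We call this a \emph{jump}.

A \emph{slide} is an equivariant homotopy which changes only the component in~$W$. A \emph{deformation} is a finite sequence of jumps and slides.
\end{dfn}

Since $Y$ is free, we can partition $B$ and so break a jump into finitely many jumps, in each of which the changes are as far apart as we like.

\begin{lem}\label{Deform}
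Let $\sm'$ be a deformation of $\sm \colon Y \to \Om_j$.
\begin{itemize}
\item[(1)] If $f$ is null, then $[f \circ \sm'] = [f \circ \sm]$.
\item[(2)] Given a lift of $\sm$ to $\Om_{j + 1}$, some deformation of it lifts~$\sm'$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Slides do not change $f \circ \sm$. For a jump whose changes are far apart, $f \circ \sm' - f \circ \sm$ has the same class as the function which is $\Delta f$ of the given move on $B$ and zero elsewhere.

(2) A free layer or a color layer can be left alone. A root layer is left alone during slides. At a jump, we correct it near each change as in Lemma~\ref{Basic}(2). Only finitely many corrections are needed, so we may first arrange that the changes are far enough apart for this to be a jump.

An arc layer is left alone at jumps. Divide each slide into short pieces. Before each piece, use a jump to replace the layer by one satisfying its conditions with $1$ in place of~$\lambda$. This is possible because $Y$ is zero dimensional. The conditions then hold throughout the piece.
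\end{proof}

\section{The homology of the layers}\label{Sec:Hom}

We now show that layers do not change the homology in positive degrees, and determine the torsion they introduce in degree zero.

\begin{lem}\label{Flat}
Let $\pi \colon X' \to X$ add a free, arc, or color layer, let $k$ be a prime field, and let $\overline{\cC} = \pi_* k / k$. Then $h_i(X; \, \overline{\cC} \otimes \cV) = 0$ for all $i \geq 1$ and all $\Gm$-sheaves $\cV$ of $k$-vector spaces. Consequently $h_i(X', X) = 0$ for $i \geq 1$, and $h_0(X', X)$ is torsion free.
\end{lem}

\begin{proof}
For a free or arc layer, $\pi_* k$ is a tensor product of sheaves indexed by the sites, each containing~$k$. Filter it by the number of nonconstant factors. The quotients other than $k$ are direct sums indexed by nonempty finite sets of sites. After tensoring with $\cV$, their cohomology groups are therefore induced, and (\ref{SS}) applies.

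For a color layer, $\overline{\cC}$ is a constant sheaf, and we show that its stalk is flat. Let $N$ be the space of locally constant $k$-valued functions on the proper $7$-colorings of $\Z$, modulo constants. For a nonconstant function there is a least $b$ such that it depends only on the coordinates in $(- \infty, b]$, and the shift changes $b$ by one. So $N$ is torsion free, hence flat, over $k[t^{\pm 1}]$.

Filter the stalk as before. The quotients are direct sums of the spaces $N^{\otimes J}$, for nonempty finite sets $J$ of cosets of $\langle s \rangle$. The stabilizer of $J$ is torsion free and virtually cyclic, so is trivial or infinite cyclic. In the second case a subgroup of finite index acts on each factor by a nonzero power of the shift. So $N^{\otimes J} \otimes V$ has no invariants, and hence no homology in positive degrees.

The fibers of $\pi$ are zero dimensional, so $h_i(X', X; k) = h_i(X; \overline{\cC})$. The last statement follows from the universal coefficient theorem.
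\end{proof}

For a root layer, filter the locally constant functions $\widehat{M} \to \F_p$ by degree. A function has degree at most $n$ if all its $(n + 1)$-fold differences vanish. The filtration is exhaustive, and translations act trivially on its quotients, which we call $D^n(M)$. Taking $n$-fold differences embeds $D^n(M)$ in $M^{\otimes n}$, naturally in the vector space~$M$. Also $D^1(M) = M$.

\begin{lem}\label{Poly}
The module $D^n(M)$ is flat for $n \geq 2$.
\end{lem}

\begin{proof}
Let $\mathcal{F}$ be the abelian category of functors $\Phi$ from $\F_p$-vector spaces to $\F_p$-vector spaces which commute with direct limits, satisfy $\Phi(0) = 0$, and have degree at most $n$ in the sense of Eilenberg and Mac~Lane. The decomposition into cross effects shows that $\Phi$ takes free $\F_p \Gm$-modules to induced modules. Apply $\Phi$ to the simplicial module associated with the resolution of~$M$. The normalized complex is a resolution of $\Phi(M)$ by summands of induced modules, and it has length at most $n$ (\cite{DP}, 4.23). So there is a largest $i$ such that $H_i(\Gm; \Phi(M) \otimes V) \neq 0$ for some $\Phi \in \mathcal{F}$ and some~$V$.

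Suppose $i \geq 2$, and choose such a $\Phi$ of least degree~$m$. The $m$th cross effect of $\Phi$ is multilinear, so the diagonal gives a natural map from $\Phi$ to a direct sum of copies of the $m$th tensor power. This map is injective on $m$th cross effects, so its kernel has degree less than~$m$. The functor $\Phi \mapsto H_i(\Gm; \Phi(M) \otimes V)$ is left exact on~$\mathcal{F}$. It vanishes on the kernel by minimality, and on tensor powers by~(\ref{TorM}). This is a contradiction, so $i \leq 1$.

Now $M^{\otimes n}$ is flat by Lemma~\ref{Basic}(1), and $H_i(\Gm; \, (M^{\otimes n} / D^n(M)) \otimes V) = 0$ for $i \geq 2$. The long exact sequence gives the result.
\end{proof}

\begin{lem}\label{Root}
Let $X' \to X$ add a root layer for $p$ and~$f$. Lift $\psi$ to a flow $\widetilde{\psi}$ with values in $\{ 0, \dots, p - 1 \}$, and set
\[
f' = \tfrac{1}{p} \big( f - (\dv \widetilde{\psi})(1) \big).
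\]
Then $p [f'] = [f]$, and $h_i(X', X) = 0$ for $i \geq 1$. The torsion subgroup of $h_0(X') / h_0(X)$ has order $p$ and is generated by~$[f']$.
\end{lem}

\begin{proof}
The function $f'$ is an integer valued layer function, and a divergence has class zero. So $p [f'] = [f]$.

Let $k$ be an algebraically closed field of characteristic different from~$p$. The relative cohomology with coefficients in $k$ is the direct sum of its isotypic components for the nontrivial characters of~$\widehat{M}$. It is induced by Lemma~\ref{Basic}(1). So $h_i(X', X; k) = 0$ for $i \geq 1$.

With coefficients in $\F_p$, the relative cohomology in degree $q$ has an invariant filtration with quotients $H^q(X; \F_p) \otimes D^n(M)$, for $n \geq 1$. By Lemma~\ref{Poly}, only $n = 1$ contributes to group homology in positive degrees. Using (\ref{SS}), (\ref{TorM}), and Lemma~\ref{Basic}(3), we get
\[
h_1(X', X; \F_p) = H^0(X; \F_p)^S = \F_p, \qquad h_i(X', X; \F_p) = 0 \mbox{ for $i \geq 2$}.
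\]
The first group is generated by $\psi$, regarded as a $1$-chain of~$\Gm$. Its Bockstein is $\pm [f']$. By the universal coefficient theorem, $h_i(X', X) = 0$ for $i \geq 1$. Moreover, the torsion subgroup of $h_0(X', X)$ is a $p$-group with a unique subgroup of order $p$, generated by~$[f']$.

It remains to exclude elements of larger order. On $X' \times \widehat{M}$, let $\theta$ be the equivariant homeomorphism $(\om, \psi, c) \mapsto (\om, \, \psi + c, \, c)$. Let $x \in h_0(X')$ have finite order modulo $h_0(X)$. Pull $x$ back to $X' \times \widehat{M}$, and set $y(x) = \theta^* x - x$. This is a torsion element which vanishes on $X' \times \{ 0 \}$, so it lies in the summand $h_0(X' \times \widehat{M}, \, X')$.

We claim that $h_0(\widehat{M}, \mathrm{pt})$ embeds in this summand with torsion free cokernel. The third term in the corresponding exact sequence is computed as above, with the reduced cohomology of $X'$ in place of the cohomology of~$X$. An $\F_p$-valued function which is $S$-invariant modulo constants is invariant under a subgroup of finite index. So $\widetilde{H}^0(X'; \F_p)^S = 0$ by Lemma~\ref{Basic}(3). The third term therefore vanishes in positive degrees over every prime field, which proves the claim.

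Thus $y(x)$ is pulled back from $\widehat{M}$, and is fixed by~$\theta^*$. Since $\theta^p = 1$, we get $p \, y(x) = 0$. Finally, $y([f'])$ is the class of $- \frac{1}{p} (\dv \widetilde{c})(1)$, since the carries form an integer valued flow. This class is nonzero, by the first part of the proof applied to $\widehat{M} \to \mathrm{pt}$. So $y$ is injective on the torsion subgroup of $h_0(X') / h_0(X)$, which therefore has exponent~$p$.
\end{proof}

Call an infinite tower \emph{complete} if it includes every arc layer, every color layer, and a free layer for every finite alphabet. Its inverse limit $\Om$ is free, because of the color layers. The arc layers determine the component in~$W$. So $\Om$ is zero dimensional, and all locally constant functions on it are layer functions. By Lemma~\ref{Basic}(2), the set of values of $\Delta f$ is the same at all levels at which $f$ is defined. It depends only on the class of~$f$.

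\begin{lem}\label{Null}
Let $\Om$ be the limit of a complete tower. If $f \colon \Om \to \Z$ is null, then $[f] \in \Q [1]$ in $h_0(\Om; \Q)$.
\end{lem}

\begin{proof}
We first remove the root layers, allowing rational values. Regard $f$ as a function on some $\Om_j$. The group $\widehat{M}$ of the last root layer acts on $\Om_j$. Decompose $f$ into its finitely many isotypic components. Translating them, we may replace $f$ by $f_0 + \sum_m f_m$, where $f_0$ is the average over $\widehat{M}$ and the nontrivial characters $m$ lie in distinct $\Gm$-orbits. Adding a finitely supported cycle $c$ is a move, so
\[
\sum_m \sum_{\gm \in \Gm} \big( m(\gm c) - 1 \big) f_m(\gm \om) = 0
\]
for all~$\om$. By Lemma~\ref{Basic}(1), the terms belong to distinct characters, and for each $m$ there is $c$ with $m(c) \neq 1$. So every $f_m$ is zero. Thus $f$ has the same class as $f_0$, which is null and does not involve this layer. Repeat this for the earlier root layers.

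We may now assume that $f$ is defined on the space $\Om'$ obtained from $\Om$ by omitting all root layers. Let $Y = \Om' \times_W \Om'$. We claim that, in any finite set of layers, the two projections $Y \to \Om'$ are connected by jumps. Free and arc layers can be changed directly. Given two colorings $a$ and $a'$, use the seven colors to choose, greedily and equivariantly, a coloring $a''$ whose value at each site differs from the values of $a$, $a'$, and $a''$ at both neighbors. Then change $a$ to $a''$, and $a''$ to $a'$, one color class of $a$ at a time. This proves the claim. By Lemma~\ref{Deform}(1), the two pullbacks of $[f]$ to $Y$ agree.

Let $\cC$ be the direct image on $W$ of the constant sheaf $\Q$ on $\Om'$, and let $\overline{\cC} = \cC / \Q$. We have shown that $[f \otimes 1] = [1 \otimes f]$ in $h_0(W; \, \cC \otimes \cC)$. So $[f \otimes 1] = 0$ in $h_0(W; \, \overline{\cC} \otimes \cC)$. Applying Lemma~\ref{Flat} one layer at a time gives $h_1(W; \, \overline{\cC} \otimes \overline{\cC}) = 0$. Hence $[f] = 0$ in $h_0(W; \overline{\cC})$, and $[f]$ comes from $h_0(W; \Q) = \Q [1]$.
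\end{proof}

The \emph{hull} of an element $u$ of an abelian group is the subgroup of elements which have a nonzero multiple in $\Z u$. It includes the torsion subgroup. Call $f \colon \Om \to \Z^r$ \emph{full} if the values of $\Delta f$ generate~$\Z^r$. Functions with class in the hull of $[1]$ are null. So the components of a full function are independent modulo this hull.

\begin{prp}\label{Universal}
Let $G_0$ be a countable abelian group which is the hull of an element $u$ of infinite order. There is a complete tower whose limit $\Om$ has the following properties.
\begin{itemize}
\item[(1)] $h_n(W) \to h_n(\Om)$ is an isomorphism for $n \geq 1$.
\item[(2)] The hull of $[1]$ in $h_0(\Om)$ is isomorphic to $G_0$, with $[1]$ corresponding to~$u$.
\item[(3)] Given a full function $b$ and finitely many elements of $h_0(\Om)$, we can append components to $b$ to get a full function whose components, together with $G_0$, generate a subgroup containing those elements.
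\end{itemize}
\end{prp}

\begin{proof}
Write $G_0$ as the union of a chain of subgroups which starts with $\Z u$ and has prime indices. Besides the layers needed for completeness, we add root layers for two purposes. Inductively, the hull of $[1]$ in $h_0(\Om_j)$ will be a member $G'$ of the chain, represented by null layer functions. By Lemma~\ref{Flat}, the other kinds of layers do not change it.

First, suppose that the next member of the chain is generated by $G'$ and $x$, with $p x \in G'$. Add a root layer for $p$ and a null function representing~$p x$. By Lemma~\ref{Root}, the new hull is that next member.

Second, let $f$ be $p$-null. If $[f] \notin G' + p h_0(\Om_j)$, add a root layer for $p$ and~$f$. This does not change the hull. Indeed, an element of the new hull has the form $a [f'] + y$, with $0 \leq a < p$ and $y \in h_0(\Om_j)$. Then $a [f] + p y \in G'$, which forces $a = 0$.

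There are countably many tasks at each level, so we can schedule all of them. Then (1) and~(2) hold. In addition, every $p$-null function has class in $G_0 + p h_0(\Om)$. By induction on $n \geq 1$, if all values of $\Delta f$ are in $n \Z$ then $[f] \in G_0 + n h_0(\Om)$. Lemma~\ref{Null} gives this for $n = 0$.

For~(3), let $g$ consist of the components of $b$ and representatives of the given elements. After a change of basis, the values of $\Delta g$ generate $\bigoplus_i n_i \Z$. Write $[g_i] \in G_0 + n_i [f_i]$. The $f_i$ with $n_i \neq 0$ form a full function. Let $L$ be the group they generate together with~$G_0$. Then $L / G_0$ is free, and its dual is generated by the moves, so every basis of it gives a full function. Since $b$ is full, its components are part of a basis.
\end{proof}

\section{Rewriting inside tiles}\label{Sec:Rewrite}

Fix $\Om$ as in Proposition~\ref{Universal}. Call an equivariant map $\ph \colon \Om \to \Om$ \emph{admissible} if, for every $j$, its composite with the projection to $\Om_j$ is a deformation of that projection. By Lemma~\ref{Deform}(2), any deformation of one projection comes from an admissible map. An admissible map induces the identity on $G_0$, by Lemma~\ref{Deform}(1). It also induces the identity on $h_n(\Om)$ for $n \geq 1$, by Proposition~\ref{Universal}(1) and homotopy invariance. Our aim here is to prescribe its effect on the rest of $h_0(\Om)$.

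A \emph{standard measure} on $\Om$ is obtained by choosing $z \in W$ according to Haar measure, and then choosing the layers in order, as follows.
\begin{itemize}
\item In a free layer, the coordinates are independent, with a common distribution of full support.
\item In an arc layer, the coordinates are independent. Their probabilities are given by a partition of unity on the circle whose members are positive exactly on the open arcs.
\item In a color layer, the cosets are independent, and each carries the stationary Markov chain which passes to any other color with probability~$\frac{1}{6}$.
\item A root layer has the translation invariant distribution on its coset of~$\widehat{M}$.
\end{itemize}
Integrating over the $j$th layer is an equivariant operator $E_j \colon C(\Om_j) \to C(\Om_{j - 1})$. Let $E_0$ be the Haar integral. Standard measures are invariant.

\begin{lem}\label{Support}
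Standard measures have full support. Moreover, given a layer function $f$ on $\Om_j$ and a move in $\Om_j$, there is a nonempty compact open set $V \subset \Om$ on whose image in $\Om_j$ the same change of coordinates is a move, with the same value of $\Delta f$.
\end{lem}

\begin{proof}
Fix $\om \in \Om_j$, finitely many of its coordinates, and finitely many arc conditions which hold at its image in~$W$. We claim that, with positive probability, a random point has these coordinates and satisfies these conditions strictly. Recall that the divergence has a continuous right inverse. So a root layer agrees with $\om$ on a given finite set with positive conditional probability, provided the earlier layers agree with $\om$ on a larger finite set. Working downwards, we reduce to finitely many coordinates in the other layers. By the choice of $\lambda$, all the arc conditions involved hold strictly on a nonempty open subset of~$W$. The claim follows.

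This gives full support. For the second statement, use the arc conditions for the new values, and enough coordinates to check the other conditions and to determine $\Delta f$.
\end{proof}

\begin{lem}\label{Resample}
Let $\sm \colon \Om \to \Om_j$ be equivariant, let $\Phi \in C(\Om_j, \R^r)$, and let $\ep > 0$. There is a deformation $\sm'$ of $\sm$, changing only the $j$th layer if $j \geq 1$, such that
\[
\| \Phi \circ \sm' - (E_j \Phi) \circ \sm \|_* < \ep.
\]
\end{lem}

\begin{proof}
We may assume that $\Phi$ involves only finitely many coordinates of the $j$th layer or, if $j = 0$, that it is a trigonometric polynomial. Take a castle with very invariant shapes. For a point $y$ in a base with shape $F$, we make a random change of $\sm(y)$. It is supported in $F$, away from a margin whose width does not depend on the castle.

For a free or arc layer, choose those coordinates afresh. For a color layer, do the same, and then recolor the adjacent sites to remove conflicts. For a root layer, add a uniformly distributed cycle supported there. For $j = 0$, translate by the image of a random element of $((\R / \Z)^{\N})^{\Gm}$ supported there, whose first $N$ components at each site are independent and uniform in $\frac{1}{N} \Z / \Z$. Here $N$ is large, depending on~$\Phi$.

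In each case there are finitely many outcomes~$\om'$. For every $\gm \in F$ outside a larger margin, again independent of the castle, the expectation of $\Phi(\gm \om')$ is $(E_j \Phi)(\gm \sm(y))$. For a root layer this uses Lemma~\ref{Basic}(1). The expected total error on the tile is therefore less than $\frac{\ep}{4} |F|$. Outcomes with positive probability remain legal for nearby~$y$. So after subdividing the bases we may use the same outcomes and probabilities throughout each base.

To remove the randomness, take a second castle, with much larger shapes~$F'$. Group the small tiles according to the large tile which contains their base point.  If the changes are made independently, the total error in one group has variance $O(|F'|)$. So some choice of outcomes gives a total error within $\frac{\ep}{4} |F'|$ of its expectation. This is an open condition, so the choice can be made in a locally constant way on the bases of the second castle. The result is a jump, or for $j = 0$ the end of a slide obtained by scaling the translations. Integration against any invariant measure gives the estimate.
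\end{proof}

\begin{prp}\label{Rewrite}
Let $\nu_1, \dots, \nu_m$ be standard measures which differ only in the distribution used for one free layer. Let $f \colon \Om \to \Z^r$ be full, and let $\mathcal{U}$ be a finite collection of nonempty compact open sets. Then there is $\delta > 0$ with the following property. Let $g \colon \Om \to \Z^r$ be such that $\Av(g)$ lies within $\delta$ of the convex hull of the $\nu_a(f)$. Then there is an admissible map $\ph$ such that $[f_i \circ \ph] = [g_i]$ for all $i$, and $\mu(\ph^{-1}(U)) > 0$ for all $U \in \mathcal{U}$ and all invariant probability measures~$\mu$.
\end{prp}

\begin{proof}
Choose $j$ so that $f$ and $\mathcal{U}$ come from~$\Om_j$. Moves can be reversed. So there are finitely many moves in $\Om_j$, and a constant $C$, such that every $v \in \Z^r$ is a sum of at most $C |v|$ of the corresponding values of $\Delta f$. Let $V_1, \dots, V_l$ be sets for these moves as in Lemma~\ref{Support}. Choose $c > 0$ so that these sets, and those in $\mathcal{U}$, have measure greater than $3 c$ for every~$\nu_a$. Let $\Phi$ consist of $f$ and the characteristic functions of all these sets.

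We first construct an admissible map $\ph_0$ such that $\| f \circ \ph_0 - g \|_* < 2 \delta$, and such that the inverse images of all these sets have measure greater than $2 c$ for every invariant probability measure. Let $k$ be the index of the distinguished free layer. Integrating $\Phi$ over the later layers gives a function $\Psi$ on $\Om_k$. Integrating this over the $k$th layer, with the distribution used for $\nu_a$, gives a function $\Psi_a$ on $\Om_{k - 1}$. Starting with the projections, apply Lemma~\ref{Resample} at levels $0, \dots, k - 1$, lifting after each step. We get a deformation $\sm$ for which all the numbers $\| \Psi_a \circ \sm - \nu_a(\Phi) \|_*$ are as small as we like.

At level $k$, repeat the proof of Lemma~\ref{Resample} with one change. On each tile choose a probability vector $q$ such that the average of $g$ is within $\frac{3}{2} \delta$ of $\sum_a q_a \nu_a(f)$. The random change consists of choosing $a$ according to $q$, and then choosing the coordinates as for~$\nu_a$. The expected average of $\Psi$ on the tile is then close to $\sum_a q_a \nu_a(\Phi)$. Applying Lemma~\ref{Resample} at the remaining levels on which $\Phi$ depends gives~$\ph_0$.

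Now take a castle with sufficiently invariant shapes. On a tile of shape $F$, the sum $v$ of $g - f \circ \ph_0$ satisfies $|v| \leq 3 \delta |F|$. For each $i$, at least $c |F|$ points far from the boundary of the tile lie in $\ph_0^{-1}(V_i)$. Write $v$ as a sum of at most $3 C \delta |F|$ of our values of $\Delta f$. For each summand, select a point at which the corresponding move can be made, keeping the selected points so far apart that the moves do not interact. Each selection excludes at most $C'$ points, where $C'$ depends only on $f$, the level $j$, and the moves. So the selection is possible if $3 C C' \delta < c$.

Make these choices in a locally constant way on the bases, and lift the resulting jump to an admissible map~$\ph$. Then $g - f \circ \ph$ has sum zero on every tile. The measures of the sets $\ph^{-1}(U)$ differ from those of $\ph_0^{-1}(U)$ by at most a fixed multiple of~$\delta$. They are therefore positive if $\delta$ is small enough.
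\end{proof}

\section{Actions with prescribed homology}\label{Sec:Realize}

In this section we form the inverse limit. For a metrizable Choquet simplex $T$, let $\Aff(T)$ be the space of real continuous affine functions on~$T$. A \emph{standard family} on $T$ is a family of measures $\nu_{\tau} = \sum_a q_a(\tau) \nu_a$, in which the $\nu_a$ are as in Proposition~\ref{Rewrite}, and the $q_a \in \Aff(T)$ are nonnegative with sum~$1$.

\begin{lem}\label{Code}
Let $\kappa \colon T \to \R^r$ be continuous and affine, and let $\ep > 0$. Then there are a full function $b \colon \Om \to \Z^r$ and a standard family such that $\nu_{\tau}(b) = \kappa(\tau)$ for all $\tau \in T$, and $\Av(b)$ lies within $\ep$ of~$\kappa(T)$.
\end{lem}

\begin{proof}
Choose $v_1, \dots, v_m$ within $\frac{\ep}{2}$ of $\kappa(T)$ whose convex hull is a neighborhood of $\kappa(T)$. Use a free layer with alphabet $\{ 1, \dots, m \} \times \{ 0, e_1, \dots, e_r \}$, where the $e_i$ are the standard basis vectors. Take a castle with large shapes which depends only on the color layers. Suppose $\om$ is in a base with shape $F$, and the free layer has coordinate $(a, w)$ at the site~$1$. Set $b(\om) = \lfloor |F| v_a \rfloor + w$, rounding each component. Set $b = 0$ off the bases.

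Changing $w$ at one base point shows that $b$ is full. The condition on $\Av(b)$ holds if the shapes are large. Let $\nu_a$ use a distribution almost concentrated at $(a, 0)$. Since the free layer is independent of the color layers, $\nu_a(b)$ is close to~$v_a$. So the convex hull of the $\nu_a(b)$ contains $\kappa(T)$. The map $q \mapsto \sum_a q_a \nu_a(b)$ from probability vectors onto this polytope is open. By Lazar's selection theorem~\cite{La}, $\kappa$ has a continuous affine lift.
\end{proof}

\begin{thm}\label{Realize}
Let $\Gm$ be a countable torsion free amenable group which is not locally cyclic, and let $K$ be a countable abelian group satisfying one of the conditions of Lemma~\ref{Torus}. Let $G$ be a countable abelian group, let $u \in G$, and let $T$ be a nonempty metrizable Choquet simplex. Let $\rho \colon G \to \Aff(T)$ be a homomorphism with dense range and $\rho(u) = 1$. Then $\Gm$ has a free minimal action on the Cantor set $X$ such that:
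\begin{itemize}
\item[(1)] $H_0(\Gm; C(X, \Z)) \cong G$, with $[1]$ corresponding to~$u$.
\item[(2)] The invariant probability measures form a simplex affinely homeomorphic to $T$, and integration corresponds to~$\rho$.
\item[(3)] The natural map $H_n(\Gm) \to H_n(\Gm; C(X, \Z))$ is split injective with cokernel $K$ for $n = 1$, and is an isomorphism for $n \geq 2$.
\end{itemize}
\end{thm}

\begin{proof}
Let $G_0$ be the hull of $u$, let $\Om$ be as in Proposition~\ref{Universal}, and set $H = h_0(\Om)$. Identify $G_0$ with a subgroup of~$H$. For $x \in G_0$, the function $\rho(x)$ is a constant, equal to the integral of $x$ for every invariant probability measure. Enumerate $G$ as $x_1, x_2, \dots$.

We construct subgroups $G_1 \subset G_2 \subset \cdots$ of $G$ containing $G_0$, homomorphisms $\beta_n \colon G_n \to H$ which are the identity on $G_0$, standard families $\nu_{\tau}^n$, and admissible maps~$\ph_n$. The group $G_n / G_0$ will be finitely generated, hence free. The map $\beta_n$ will take a basis of a complement of $G_0$ to the classes of the components of a full function $b_n$, and we will have
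\begin{equation}\label{Pair}
\nu_{\tau}^n(\beta_n(x)) = \rho(x)(\tau) \qquad \mbox{for $x \in G_n$ and $\tau \in T$}.
\end{equation}
Start with $G_1 = G_0$ and any standard measure. We regard $\ph_n$ as a map from the $(n + 1)$st copy of $\Om$ to the $n$th.

Suppose we have reached stage~$n$. Use Proposition~\ref{Universal}(3) to extend $b_n$ to a full function~$f$. We require that the group $L_n$ generated by $G_0$ and the components of $f$ contain the pullbacks of the first $n$ elements of $H$ from each of the first $n$ copies. Choose a partition $\mathcal{U}$ of $\Om$ into nonempty compact open sets whose images in each of the first $n$ copies have diameter less than~$\frac{1}{n}$. Let $\delta$ be given by Proposition~\ref{Rewrite} for $f$, $\mathcal{U}$, and the measures which make up~$\nu_{\tau}^n$.

Since $\rho$ has dense range, we can extend $\beta_n^{-1}$ to a homomorphism $\alpha \colon L_n \to G$ such that, applying $\rho \circ \alpha$ componentwise,
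\[
| \rho(\alpha([f]))(\tau) - \nu_{\tau}^n(f) | < \tfrac{1}{2} \delta \qquad \mbox{for all $\tau \in T$}.
\]
Let $G_{n + 1}$ be generated by $\alpha(L_n)$ and~$x_n$. Apply Lemma~\ref{Code} to the images under $\rho$ of a basis of a complement of $G_0$ in $G_{n + 1}$. This gives $b_{n + 1}$, $\beta_{n + 1}$, and $\nu_{\tau}^{n + 1}$ satisfying~(\ref{Pair}). We take $\ep$ so small that two things hold. First, a function $g$ representing $\beta_{n + 1}(\alpha([f]))$ satisfies the hypothesis of Proposition~\ref{Rewrite}. Second, for every invariant probability measure $\mu$ there is $\tau \in T$ with
\begin{equation}\label{Near}
| \mu(\beta_{n + 1}(x_i)) - \rho(x_i)(\tau) | < \tfrac{1}{n} \qquad \mbox{for $i \leq n$}.
\end{equation}
Proposition~\ref{Rewrite} provides $\ph_n$ with $\ph_n^* = \beta_{n + 1} \circ \alpha$ on~$L_n$. In particular, $\ph_n^* \circ \beta_n = \beta_{n + 1} |_{G_n}$. This completes the induction.

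Let $X$ be the inverse limit. It is zero dimensional, and the action is free. By the choice of the partitions, every invariant probability measure on $X$ has full support. Since $\Gm$ is amenable, the action is minimal. Being infinite, $X$ is the Cantor set. Part~(3) holds because $\ph_n^*$ is the identity in positive degrees.

The maps $\beta_n$ define a homomorphism $\beta \colon G \to h_0(X)$. It is injective because each $\beta_n$ is injective. It is surjective because every element of $h_0(X)$ comes from some~$L_n$. This proves~(1).

Let $\mu$ be an invariant probability measure on~$X$. By (\ref{Near}) and compactness, there is $\tau \in T$ with $\mu(\beta(x)) = \rho(x)(\tau)$ for all $x \in G$. It is unique because $\rho$ has dense range. The map $\mu \mapsto \tau$ is continuous and affine, and it is injective because $\beta$ is surjective. Given $\tau$, push the measures $\nu_{\tau}^n$ forward to the earlier copies of $\Om$, and pass to a subsequence along which they converge on every copy. The limits define an invariant probability measure on $X$, which corresponds to $\tau$ by~(\ref{Pair}). This proves~(2).
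\end{proof}

\section{The crossed products}\label{Sec:CP}

We now compute K-theory and apply the classification theorem. For a torsion free amenable group $\Gm$, the Baum-Connes conjecture with coefficients holds~\cite{HK}. So for a separable $\Gm$-algebra $B$ there is a natural convergent spectral sequence
\[
H_i(\Gm; K_j(B)) \Longrightarrow K_{i + j}(C^*(\Gm, B)).
\]
(See Section~6 of~\cite{Ka}.) Also, the canonical trace is integer valued on $K_0(C^*(\Gm))$. Writing $\widetilde{K}_0(C^*(\Gm))$ for its kernel, we have $K_0(C^*(\Gm)) = \Z [1] \oplus \widetilde{K}_0(C^*(\Gm))$.

\begin{prp}\label{KTh}
For the action in Theorem~\ref{Realize},
\[
K_0(C^*(\Gm, X)) \cong G \oplus \widetilde{K}_0(C^*(\Gm)) \qquad \mbox{and} \qquad K_1(C^*(\Gm, X)) \cong K \oplus K_1(C^*(\Gm)).
\]
The class of the identity is $(u, 0)$, the tracial state space is $T$, and the pairing is $(x, y) \mapsto \rho(x)$.
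\end{prp}

\begin{proof}
Let $R_0$ and $R_1$ be the relative K-groups of the inclusion of $C^*(\Gm)$ in $C^*(\Gm, X)$. The homology of $\Gm$ with coefficients in $C(X, \Z) / \Z$ is $G / \Z u$ in degree~$0$, $K$ in degree~$1$, and zero otherwise. The spectral sequence for the mapping cone of $\C \to C(X)$ therefore gives $R_0 = G / \Z u$ and $R_1 = K$.

Since $K_1(C(X)) = 0$, the spectral sequence for $C(X)$ gives homomorphisms $H_i(\Gm; C(X, \Z)) \to K_i(C^*(\Gm, X))$ for $i = 0, 1$. By naturality, their composites with the maps to $R_i$ are the quotient maps. So the six term exact sequence breaks into
\[
0 \to K_i(C^*(\Gm)) \to K_i(C^*(\Gm, X)) \to R_i \to 0.
\]
For $i = 1$, the summand $K$ of the first homology gives a splitting. For $i = 0$, the Five Lemma shows that $G \oplus \widetilde{K}_0(C^*(\Gm)) \to K_0(C^*(\Gm, X))$ is an isomorphism.

Since the action is free, the tracial states are those induced by invariant probability measures. They all restrict to the canonical trace on $C^*(\Gm)$.
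\end{proof}

We use two facts about stably finite classifiable C*-algebras. First, such an algebra $A$ is determined up to isomorphism by the groups $K_0(A)$ and $K_1(A)$, the class of the identity, the tracial state space $T(A)$, and the pairing $\rho_A \colon K_0(A) \to \Aff(T(A))$. (See~\cite{CGSTW}, and the references there for the history.) Second, $A$ has real rank zero if and only if $\rho_A$ has dense range~\cite{Ro}.

\begin{thm}\label{Main}
There is a countable torsion free amenable group which contains $\Z^4$ and is acyclic, that is, has no integral homology in positive degrees. For any such group $\Gm$ and any C*-algebra $A$, the following are equivalent:
\begin{itemize}
\item[(1)] $A$ is classifiable and stably finite, and has real rank zero.
\item[(2)] $A \cong C^*(\Gm, X)$ for a free minimal action of $\Gm$ on the Cantor set~$X$.
\item[(3)] $A$ is isomorphic to the crossed product of the Cantor set by a free minimal action of some countable amenable group.
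\end{itemize}
\end{thm}

\begin{proof}
Every countable torsion free amenable group embeds in one which is acyclic~\cite{CHS}. So $\Gm$ exists, and the spectral sequence shows that $\widetilde{K}_0(C^*(\Gm))$ and $K_1(C^*(\Gm))$ are zero. Clearly (2) implies~(3).

That (3) implies~(1) is known. The crossed product is simple and nuclear and has a trace. It satisfies the Universal Coefficient Theorem by~\cite{Tu}, and is $\mathcal{Z}$-stable by~\cite{GL}. Let $h \colon X \to [0, 1]$ be continuous. By taking a suitable number of levels from each tower of a castle, we find a compact open set whose measure is close to the integral of $h$ for all invariant probability measures. So $\rho_A$ has dense range.

Assume~(1). Apply Theorem~\ref{Realize} with $G = K_0(A)$, $u = [1]$, $K = K_1(A)$, $T = T(A)$, and $\rho = \rho_A$. The crossed product is classifiable by the previous paragraph, and has the same invariant as $A$ by Proposition~\ref{KTh}. So it is isomorphic to~$A$.
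\end{proof}

\section{Examples and questions}

We record two special cases, and indicate what remains open for a fixed group.

\begin{exa}
Let $\Gm$ be any nontrivial countable torsion free acyclic amenable group. It is perfect, so is not locally cyclic, and Theorem~\ref{Realize} applies with $K = 0$. Therefore every infinite dimensional simple unital AF algebra is the crossed product of the Cantor set by a free minimal action of~$\Gm$.
\end{exa}

\begin{exa}\label{Zd}
Let $A$ be as in Theorem~\ref{Main}(1), and let $d \geq 4$. There is a free minimal action of $\Z^d$ on the Cantor set with
\[
K_0(C^*(\Z^d, X)) \cong K_0(A) \oplus \Z^{2^{d - 1} - 1} \qquad \mbox{and} \qquad K_1(C^*(\Z^d, X)) \cong K_1(A) \oplus \Z^{2^{d - 1}},
\]
and with the unit, traces, and pairing of~$A$. The same is true for $d = 3$ if $K_1(A)$ is torsion free, and for $d = 2$ if $K_1(A) = 0$.
\end{exa}

Some restriction on the group is necessary in Theorem~\ref{Realize}. The coinvariants of a minimal action of $\Z$ on the Cantor set are torsion free, and so is the first homology of a minimal action of~$\Z^2$. We do not know an obstruction for~$\Z^3$.

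\begin{qst}
Can $\Z^3$ and $\Z^4$ be replaced by $\Z^2$ and $\Z^3$ in the hypotheses of Theorem~\ref{Realize}?
\end{qst}

Example~\ref{Zd} does not give every crossed product by $\Z^d$, because the K-theory of $C^*(\Z^d)$ need not be a direct summand. It fails to be one for odometers.

\begin{qst}
For fixed $d \geq 2$, which inclusions $K_*(C^*(\Z^d)) \to K_*(C^*(\Z^d, X))$ arise from free minimal actions on the Cantor set?
\end{qst}

\end{document}
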